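\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{cnjture}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmrk}[equation]{\bf Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\h}{\mathfrak h}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
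\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{An Orthogonality Relation for $\GL(n,\R)$ with Indices up to High Powers of the Conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The strength of an orthogonality relation for Fourier coefficients depends on how large the indices may be. For Maass cusp forms on $\GL(n)$, the trace formula estimates in the literature stop at, or well before, the square of the conductor. We prove an unconditional orthogonality relation for $\SL(n,\Z)$, with a power savings error term, that holds for all indices up to the $\kappa^{th}$ power of the conductor as soon as $n\ge 4(\kappa+1)^3$. In particular, the Ramanujan conjecture holds in mean square at each individual prime in this range. No Kloosterman sums are estimated. We show instead that the cuspidal part of a Poincar\'e series is close to the term attached to the shortest lattice vector, by a geometric form of the twisting argument of Luo, Rudnick and Sarnak.
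\end{abstract}

\keywords{Orthogonality relation, Maass cusp forms, Poincar\'e series, Whittaker functions, mirabolic subgroup, geometry of numbers.}

\maketitle
\tableofcontents

\section{\bf Introduction and Main Theorem}

Let $q$ be a prime. The average of $\chi(\ell)\overline{\chi(m)}$ over the Dirichlet characters $\chi$ (mod $q$) is $1$ if $\ell=m$ and $0$ otherwise, for all $1\le \ell,m<q$. In applications the range of $\ell$ and $m$ matters as much as the identity itself. This paper is about the corresponding range for Maass cusp forms on $\GL(n)$.

Let $\phi_1,\phi_2,\ldots$ be an orthogonal basis of even Hecke--Maass cusp forms for $\SL(n,\Z)$. We write $\alpha^{(j)}\in\C^n$ for the Langlands parameter of $\phi_j$, and $A_j(M)$, with $M=(m_1,\ldots,m_{n-1})\in\Z_+^{n-1}$, for its Fourier coefficients, normalized by $A_j(1,\ldots,1)=1$. Set $\mathcal L_j=L(1,\Ad\phi_j)$. There are about $T^{n(n+1)/2-1}$ forms with Laplace eigenvalue at most $T^2$, and almost all of them have analytic conductor about $T^n$. The following conjecture is due to Zhou \cite{Zho14}. The version with an error term was put forward by Goldfeld, Stade and Woodbury \cite{GSW21}.

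\begin{cnjture}{\bf (Orthogonality relation)}\label{Conj}
Let $h_T$ be a suitable positive test function concentrated on Laplace eigenvalues up to $T^2$. There is $\eta>0$ such that
$$\sum_{j=1}^\infty A_j(L)\overline{A_j(M)}\,\frac{h_T(\alpha^{(j)})}{\mathcal L_j}=\Big(\delta_{L,M}+\cO_{L,M}\big(T^{-\eta}\big)\Big)\sum_{j=1}^\infty\frac{h_T(\alpha^{(j)})}{\mathcal L_j}.$$
\end{cnjture}

The applications to Sato--Tate laws, exceptional eigenvalues and L-functions require $L=(\ell,1,\ldots,1)$ and $M=(m,1,\ldots,1)$ to grow with $T$. We recall what is known about this.

The case $n=2$ goes back to Bruggeman \cite{Bru78}. Here Weil's bound for Kloosterman sums allows $\ell,m\le T^{4-\eps}$, which is essentially the square of the conductor. For $n=3$ see \cite{Blo13}, \cite{GK13}, \cite{BBR14}. For $n=4$ the relation of \cite{GSW21} is an asymptotic formula when $\ell m\le T^{2/3-\eps}$. Its extension to all $n$ in \cite{GSW22} covers $\ell m\le T^{4(n-1)/(n^2+13)-\eps}$. These two papers assume temperedness at infinity, and for $n>5$ two further conjectures. Matz and Templier \cite{MT21} treat the problem without the weights $\mathcal L_j$, for indices up to a small power of $T$.

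Longer ranges have been reached in other families. Jana \cite{Jan21} orders the generic spectrum by analytic conductor and obtains an orthogonality relation for $\ell,m$ up to a small multiple of the conductor. For cusp forms of prime level $q$, Blomer \cite[Theorem 2]{Blo23} proves an essentially sharp upper bound for the mean square of the $m^{th}$ Hecke eigenvalue when $m\ll q^2$. He points out that this is what square root cancellation in all Kloosterman sums would give. Thus the square of the conductor is a natural limit for the Kuznetsov formula in every rank. We show that any fixed power of the conductor can be reached once the rank is large enough.

\subsection{\bf Main Theorem}
We work with the test function
$$h_{T,R}(\alpha):=e^{\frac{\alpha_1^2+\cdots+\alpha_n^2}{T^2}}\prod_{1\le i\ne l\le n}\frac{\Gamma\left(\frac{R+\alpha_i-\alpha_l}{2}\right)}{\Gamma\left(\frac{1+\alpha_i-\alpha_l}{2}\right)},$$
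and we measure the size of an index by $\|M\|:=m_1m_2^2\cdots m_{n-1}^{n-1}$.

\begin{thm}{\bf (Main Theorem)}\label{Main}
Let $\kappa\ge1$ be an integer and let $n\ge4(\kappa+1)^3$. There exist $\eta>0$ and $R_0>0$, depending only on $n$, for which the following holds. Fix $R\ge R_0$. Suppose that $L,M\in\Z_+^{n-1}$ satisfy $\ell_i=m_i=1$ for $i\ge4\kappa$, and that
$$\boxed{\;\|L\|,\ \|M\|\;\le\;(T^n)^{\kappa}.\;}$$
Then, as $T\to\infty$,
$$\sum_{j=1}^\infty A_j(L)\overline{A_j(M)}\,\frac{h_{T,R}(\alpha^{(j)})}{\mathcal L_j}=\Big(\delta_{L,M}+\cO_{n,R}\big(T^{-\eta}\big)\Big)\sum_{j=1}^\infty\frac{h_{T,R}(\alpha^{(j)})}{\mathcal L_j}.$$
The implied constant does not depend on $L$ or $M$.
\end{thm}

\begin{rmrk}
The theorem is unconditional. The weights $h_{T,R}(\alpha^{(j)})/\mathcal L_j$ are positive whether or not $\phi_j$ is tempered (see \eqref{Weight}). On the tempered spectrum $h_{T,R}$ is comparable to a Gaussian times $\prod_{i<l}(1+|\alpha_i-\alpha_l|)^{R-1}$, as are the test functions of \cite{GK13}.
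\end{rmrk}

\begin{rmrk}
Taking $L=M=(m,1,\ldots,1)$, we see that the $m^{th}$ Hecke eigenvalue has mean square $1+\cO(T^{-\eta})$ for \emph{every} $m\le T^{\kappa n}$. There is no average over $m$, and $m$ may be prime.
\end{rmrk}

\begin{rmrk}
For given $n$ we may take $\kappa\sim(n/4)^{1/3}$. The analogy with Dirichlet characters suggests that the indices could be almost as large as the family, which would mean $\kappa\sim n/2$. We do not reach this. The theorem concerns large rank (it passes the square of the conductor for $n\ge256$), and our value of $\eta$ is small.
\end{rmrk}

The theorem determines the distribution of a Hecke eigenvalue at a single very large prime. Let $\mathbb E_{n,T}$ denote the average over $j$ with probability weights proportional to $h_{T,R_0}(\alpha^{(j)})/\mathcal L_j$.

\begin{cor}{\bf (Gaussian law at large primes)}
Fix $B>0$ and a bounded continuous function $\Psi:\C\to\R$. Then, with $p$ running over primes,
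$$\lim_{n\to\infty}\ \limsup_{T\to\infty}\ \max_{p\le T^{Bn}}\left|\mathbb E_{n,T}\,\Psi\big(A_j(p,1,\ldots,1)\big)-\frac1\pi\int_\C\Psi(z)e^{-|z|^2}d^2z\right|=0.$$
\end{cor}

\begin{proof}
For $0\le a<n$, Schur--Weyl duality and \eqref{Shintani} give
$$A_j(p,1,\ldots,1)^a=\sum_{\tau}d_\tau\, A_j\big(p^{\tau_1-\tau_2},p^{\tau_2-\tau_3},\ldots\big).$$
Here $\tau$ runs over the partitions of $a$, the $d_\tau$ are positive integers, and $\sum_\tau d_\tau^2=a!$. Each index on the right has size $p^a$, and its entries beyond the $a^{th}$ equal $1$. So for fixed $a,b$ and large $n$, Theorem \ref{Main} shows that the mixed moment of order $(a,b)$ is $a!\,\delta_{a,b}+\cO(T^{-\eta})$, uniformly in $p\le T^{Bn}$. These are the moments of the complex Gaussian, and they determine it.
\end{proof}

We next describe the difficulties in this range, and the origin of the ideas used to deal with them.

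\vskip 6pt
$\bullet$ {\it Neither side of the Kuznetsov formula seems accessible. Bounds for individual Kloosterman sums are too weak, as noted above. On the spectral side, the Eisenstein series of type $(d,n-d)$ should make up a proportion of about $T^{-d(n-d)}$ of the family, while a cusp form on $\GL(d)$, $d\ge5$, is only known to have $m^{th}$ Hecke eigenvalue $\cO\big(m^{1/2-1/(d^2+1)+\eps}\big)$ \cite{LRS99}. For large $\kappa$ this does not make the continuous spectrum small. We therefore never estimate the norm of a Poincar\'e series, but only the norm of its cuspidal part.}

\vskip 6pt
$\bullet$ {\it A Poincar\'e series is a sum over the primitive vectors of a lattice. Counting the vectors which contribute is the higher rank form of a classical way to bound Fourier coefficients \cite[Theorem 3.2]{Iwa02}. Because cusp forms are negligible high in the cusp (compare \cite{BT20}), this count loses only a factor of about $T^{\kappa^2/2}$, which does not grow with $n$.}

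\vskip 6pt
$\bullet$ {\it This loss has to be recovered. Luo, Rudnick and Sarnak \cite{LRS99} exploit the fact that twisting by a Dirichlet character does not change the size of a Hecke eigenvalue. The main new step in this paper is to carry out such a twist on the mirabolic subgroup, where it becomes a statement about lattices: a Poincar\'e series with a single index has very little mass on lattices with an unusually short vector. This gains a factor of about $T^{-n/(8\kappa)}$, and balancing it against the loss gives the condition $n\gg\kappa^3$.}

\vskip 6pt
$\bullet$ {\it An asymptotic formula also needs a lower bound for the cuspidal part. For this we adapt the construction of cusp forms due to Lindenstrauss and Venkatesh \cite{LV07}. We normalize it by means of the Nullstellensatz and average it over many primes, so that it changes our series only by a small amount.}

\subsection{\bf Roadmap for the proof of the Main Theorem}
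Section \ref{SecBasic} introduces the Poincar\'e series $P_{M,f}$. In Section \ref{SecTrace} we single out one term $P^\flat_{M,f}$ of this series and state the cuspidal trace formula, Theorem \ref{Trace}, which says that
$$\big(\text{cuspidal part of }P_{M,f}\big)=P^\flat_{M,f}+\text{small error}.$$
We then deduce Theorem \ref{Main} from it. The other terms of $P_{M,f}$ are shown to be almost orthogonal to the cusp forms in Proposition \ref{Upper}. This rests on Theorem \ref{Mass}, which is proved in Section \ref{SecMirabolic}. In Section \ref{SecEis} we show that $P^\flat_{M,f}$ is almost cuspidal, and this finishes the proof of Theorem \ref{Trace}. Two lemmas on lattices are proved in Appendix \ref{App}.

\section{\bf Whittaker functions, Maass cusp forms, and Poincar\'e series for $\SL(n,\Z)$}\label{SecBasic}

Our general reference is \cite{Gol06}. The letter $C$ denotes a constant depending only on $n$, not always the same one. We write $\cO(T^{-\infty})$ for a quantity that is $\cO(T^{-s})$ for every $s$.

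\subsection{\bf Iwasawa coordinates}
Let $U_n$ be the group of upper triangular unipotent matrices, and put
$$\h^n=\GL(n,\R)/\big(\mathrm O(n,\R)\cdot\R^\times\big),\qquad X=\GL(n,\Z)\bs\h^n.$$
Even Maass forms are functions on $X$. Each point of $\h^n$ has a unique representative $uy$, where $u\in U_n(\R)$ and where a vector $y\in\R_+^{n-1}$ is identified with the matrix $\diag(y_1\cdots y_{n-1},\ldots,y_1,1)$. We have $\det y=\prod y_i^{n-i}$. Put $\delta(y)=\prod y_i^{i(n-i)}$ and $d^*y=\delta(y)^{-1}\prod dy_i/y_i$, so that $du\,d^*y$ is the invariant measure.

Let $\psi(u)=e^{2\pi i(u_{1,2}+\cdots+u_{n-1,n})}$ and $\psi_M(u)=\psi(MuM^{-1})$. A function $f$ on $\R_+^{n-1}$ is extended to $\h^n$ by $f(uy)=\psi(u)f(y)$, and we set $\langle f,f'\rangle=\int f\overline{f'}\,d^*y$. The nonnegative Laplacian $\Delta$ acts on such functions as a quadratic polynomial in the operators $y_i\partial/\partial y_i$ plus a constant times $\sum y_i^2$.

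If $v$ is a smooth $\mathrm O(n,\R)$-fixed vector in a unitary representation of $\PGL(n,\R)$, and $D$ is an element of degree at most $2s$ of the enveloping algebra, then by \cite[\S6]{Nel59}
\begin{equation}\label{Nelson}
\|Dv\|\ll_D\|(1+\Delta)^sv\|.
\end{equation}

\subsection{\bf Fourier--Whittaker coefficients of Maass cusp forms}
The form $\phi_j$ has Laplace eigenvalue $\lambda_j=\lambda(\alpha^{(j)})$, where $\lambda(\alpha)=\frac{n^3-n}{24}-\frac12\sum\alpha_i^2$. With $W_\alpha$ the completed Jacquet Whittaker function, we have
\begin{equation}\label{Coefficient}
\int\limits_{U_n(\Z)\bs U_n(\R)}\phi_j(ug)\overline{\psi_M(u)}\,du=\frac{A_j(M)}{\delta(M)^{1/2}}\,W_{\alpha^{(j)}}(Mg).
\end{equation}
The function $A_j$ is multiplicative, and reversing the order of the entries of $M$ replaces $A_j(M)$ by its complex conjugate. By Shintani's formula \cite{Shi76}, for $q\in\Z_{\ge0}^{n-1}$ and $p^q=(p^{q_1},\ldots,p^{q_{n-1}})$,
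\begin{equation}\label{Shintani}
A_j(p^q)=\chi_q\big(z_j(p)\big).
\end{equation}
Here $z_j(p)$ is the Satake parameter, and $\chi_q$ is the character of $\SL(n,\C)$ with highest weight $q$.

Put $w_j=W_{\alpha^{(j)}}/\|\phi_j\|$. Since $\overline{\alpha^{(j)}}$ is a permutation of $-\alpha^{(j)}$, Stade's formula \cite{Sta02} shows that for $\alpha=\alpha^{(j)}$ and large $R$ the integral $\int|W_\alpha(y)|^2(\det y)^R\,d^*y$ is a positive constant times $\prod_{i\ne l}\Gamma\big(\frac{R+\alpha_i-\alpha_l}2\big)$. By the Rankin--Selberg method, $\|\phi_j\|^2$ is a positive constant times $\mathcal L_j\prod_{i\ne l}\Gamma\big(\frac{1+\alpha_i-\alpha_l}2\big)$ (see \cite[\S2]{GSW21}). Hence, with $c>0$ independent of $j$,
\begin{equation}\label{Weight}
\frac{h_{T,R}(\alpha^{(j)})}{\mathcal L_j}=c\,e^{-2\lambda_j/T^2}\int_{\R_+^{n-1}}|w_j(y)|^2(\det y)^R\,d^*y.
\end{equation}

We also use the standard crude bounds
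\begin{equation}\label{Crude}
A_j(M)\ll(\det M)^C,\qquad\#\{j:\lambda_j\le x\}\ll x^C,\qquad\sup|D\phi_j|\ll_D\lambda_j^{C+\frac12\deg D}\,\|\phi_j\|.
\end{equation}
The last of these follows from Lemma \ref{Poincare}, \eqref{Nelson} and the Sobolev inequality. Taking for $D$ a power of a simple root vector, or of a diagonal matrix, we obtain for all $i$ and all integers $s\ge0$
\begin{equation}\label{CrudeW}
\big|y_i^s\,w_j(y)\big|+\big|(y_i\,\partial/\partial y_i)^s\,w_j(y)\big|\ll_s\lambda_j^{C+s/2}.
\end{equation}

\subsection{\bf Whittaker transform}
For $f\in C_c^\infty(\R_+^{n-1})$ put $f^\#(\alpha)=\langle W_\alpha,f\rangle$. The Plancherel formula (\cite[Chapter 15]{Wal92}, \cite{GK12}) states that $\|f\|^2=\int|f^\#(\alpha)|^2\,d\varpi(\alpha)$, for a positive measure $\varpi$ on the purely imaginary parameters.

\begin{lem}\label{Multiplier}
Let $H$ be an entire symmetric function of the Langlands parameter with $|H(\alpha)|\le C_0e^{b|\re\alpha|}$. For each $f\in C_c^\infty(\R_+^{n-1})$ there is $f_H\in C_c^\infty(\R_+^{n-1})$ with $f_H^\#=Hf^\#$ and $\|\Delta^sf_H\|\le C_0\|\Delta^sf\|$ for all $s\ge0$. In the coordinates $\log y_i$, the support of $f_H$ lies within distance $\cO(b)$ of the support of $f$.
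\end{lem}

\begin{proof}
By the Paley--Wiener theorem \cite{EHO73}, $H$ is the spherical transform of a bi-$\mathrm O(n,\R)$-invariant distribution supported in a ball of radius $\cO(b)$. Right convolution with it commutes with $\Delta$ and multiplies $W_\alpha$ by $H(\alpha)$. Let $f_H$ be the image of $f$ under the adjoint operator. The claim on the support holds because the functions $\log y_i$ are Lipschitz on $\h^n$. The claim on norms follows from the Plancherel formula.
\end{proof}

\subsection{\bf Poincar\'e series}
Let $e_1,\ldots,e_k$ be the standard row vectors, and let $\cP_k\subset\GL(k)$ be the mirabolic subgroup, consisting of the matrices with last row $e_k$. We place $\GL(k)$ in the upper left corner of $\GL(n)$. Let $N_k$ be the unipotent radical of the standard parabolic subgroup of type $(k,1,\ldots,1)$, and put $\Gamma_k=\cP_k(\Z)N_k(\Z)$. Then $\Gamma_1=U_n(\Z)$, $\Gamma_n=\cP_n(\Z)$ and $\Gamma_{k+1}=\GL(k,\Z)N_k(\Z)$. For $f\in C_c^\infty(\R_+^{n-1})$ define
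$$F^{(k)}_{M,f}(g)=\frac1{\delta(M)^{1/2}}\sum_{\gamma\in U_n(\Z)\bs\Gamma_k}f(M\gamma g),\qquad F_{M,f}=F^{(n)}_{M,f},\qquad P_{M,f}(g)=\sum_{\gamma\in\pm\Gamma_n\bs\GL(n,\Z)}F_{M,f}(\gamma g).$$
The last sum runs over the pairs $\pm v$ of primitive vectors of the lattice $\Z^ng$, where $v$ is the last row of $\gamma g$. The function $P_{M,f}$ is smooth and compactly supported on $X$. Unfolding and \eqref{Coefficient} give
\begin{equation}\label{Unfold}
\langle\phi_j,P_{M,f}\rangle=A_j(M)\,f^\#(\alpha^{(j)}).
\end{equation}

The next lemma is Parseval's identity for the Fourier expansion of Piatetski-Shapiro and Shalika \cite{Sha74}.

\begin{lem}\label{Parseval}
{\rm(a)} If $1\le k<n$ and $\omega$ is a bounded function on $\h^n$ invariant under $\Gamma_{k+1}$ and $N_k(\R)$, then
$$\int_{\Gamma_{k+1}\bs\h^n}\omega\,\big|F^{(k+1)}_{M,f}\big|^2=\int_{\Gamma_k\bs\h^n}\omega\,\big|F^{(k)}_{M,f}\big|^2.$$
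{\rm(b)} For $1\le k\le n$ we have $\big\langle F^{(k)}_{L,f},F^{(k)}_{M,f'}\big\rangle=\delta_{L,M}\langle f,f'\rangle$ in $L^2(\Gamma_k\bs\h^n)$.
\end{lem}

\begin{proof}
We have $F^{(k+1)}_{L,f}(g)=\sum_\gamma F^{(k)}_{L,f}(\gamma g)$, with $\gamma\in\cP_k(\Z)\bs\GL(k,\Z)$. The term $\gamma$ transforms under $N_k(\R)$ by the character $u\mapsto\psi_L(\gamma u\gamma^{-1})$. The last row of $\gamma$ is primitive, so this character agrees with $\psi_M$ only if $\gamma\in\cP_k(\Z)$ and $\ell_i=m_i$ for $i\le n-k$. Unfold one factor in the integral of $\omega F^{(k+1)}_{L,f}\overline{F^{(k+1)}_{M,f'}}$ and integrate over $N_k(\Z)\bs N_k(\R)$. Only the trivial coset can contribute, and we are left with the integral of $\omega F^{(k)}_{L,f}\overline{F^{(k)}_{M,f'}}$. This proves (a), and it reduces (b) to the immediate case $k=1$.
\end{proof}

\section{\bf A cuspidal trace formula for $\SL(n,\Z)$}\label{SecTrace}

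\subsection{\bf Choice of test functions}
From now on $n\ge4(\kappa+1)^3$ and
$$k:=4\kappa.$$
The number $\eps>0$ is fixed and sufficiently small in terms of $n$, and $T$ is large.

\begin{dfn}\label{Admissible}
A pair $(M,f)$, depending on $T$, is called $\eps$-admissible if
\begin{enumerate}
\item[\rm(i)] $m_i\le T^\eps$ for $i\le n-k$, and $\det M\le T^{\kappa n+\eps}$;
\item[\rm(ii)] $f$ is smooth and supported in $[T^{1-\eps},T^{1+\eps}]^{n-1}$;
\item[\rm(iii)] $\|\Delta^sf\|\ll_sT^{2s(1+\eps)}$ for $s=0,1,2,\ldots$.
\end{enumerate}
\end{dfn}

Implied constants may depend on $n$, on $\eps$ and on the constants in (iii). Those in exponents $\cO(\eps)$ depend only on $n$.

\subsection{\bf Setting up the trace formula}
Represent $g\in\h^n$ by a matrix whose last row has length one. For $1\le i<n$, let $\Lambda_i(g)$ be the lattice of rank $i$ obtained by projecting $\Z^ng$ orthogonally to the last $n-i$ rows of $g$. Up to isometry, it is invariant under $\Gamma_{i+1}$ and $N_i(\R)$. We write $\mu_1\le\mu_2\le\cdots$ for the successive minima of a lattice, and put
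$$\cG:=\big\{g\in\Gamma_n\bs\h^n\;:\;\mu_1\big(\Lambda_{n-1}(g)\big)>T^{1/2}\big\}.$$
If $g\in\cG$, every vector of $\Z^ng$ that is not a multiple of the last row is more than $T^{1/2}$ times as long as the last row. So $\cG$ injects into $X$. Let $P^\flat_{M,f}$ be the function on $X$ that equals $F_{M,f}$ on the image of $\cG$ and vanishes elsewhere. Let $\Pi$ be the orthogonal projection of $L^2(X)$ onto the cuspidal subspace.

\begin{thm}{\bf (Cuspidal trace formula)}\label{Trace}
If $(M,f)$ is $\eps$-admissible, then
\begin{equation}\label{FirstTerm}
\boxed{\;\big\|\Pi P_{M,f}-P^\flat_{M,f}\big\|\ll T^{-\eps/3}.\;}
\end{equation}
If $(L,f)$ and $(M,f')$ are $\eps$-admissible, then
\begin{equation}\label{TraceFormula}
\sum_{j=1}^\infty A_j(L)\overline{A_j(M)}\;\frac{f^\#(\alpha^{(j)})\,\overline{f'^{\,\#}(\alpha^{(j)})}}{\|\phi_j\|^2}=\delta_{L,M}\langle f',f\rangle+\cO\big(T^{-\eps/3}\big).
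\end{equation}
\end{thm}

The proof takes up Sections \ref{SecGeom}--\ref{SecEis}.

\subsection{\bf Proof of the Main Theorem}
Reversing the entries of $L$ and $M$ conjugates the sum in Theorem \ref{Main}. So we may assume that $\ell_i=m_i=1$ for $i\le n-k$ and that $\det L,\det M\le T^{\kappa n}$. By \eqref{Weight}, we have to evaluate
$$\mathcal C(L,M):=\sum_jA_j(L)\overline{A_j(M)}\,e^{-2\lambda_j/T^2}\int|w_j(y)|^2(\det y)^R\,d^*y.$$
Put $\mathcal N=T^{Rn(n-1)/2+n-1}$, and fix $\eps'>0$ such that $\mathcal N^{\eps'}\le T^{\eps/12}$. In this subsection implied constants may also depend on $R$.

Choose a real $\omega\in C_c^\infty\big((-1,1)^{n-1}\big)$ with $\sum_{a\in\Z^{n-1}}\omega(x-a)^2=1$. For $a,b\in\Z^{n-1}$ let $D_a$ be the value of $\det y$ at $\log y=a$, and put
$$f_{a,b}(y)=2^{-\frac{n-1}2}\,\delta(y)^{\frac12}\Big(\frac{\det y}{D_a}\Big)^{\frac R2}\,\omega(\log y-a)\,e^{\pi i\,b\cdot\log y}.$$
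Then $\|f_{a,b}\|\asymp1$. Parseval's identity on the cubes $a+[-1,1]^{n-1}$ gives
$$\mathcal C(L,M)=\sum_{a,b}D_a^R\;\mathcal C_{a,b},\qquad\mathcal C_{a,b}:=\sum_jA_j(L)\overline{A_j(M)}\,e^{-2\lambda_j/T^2}\,|\langle w_j,f_{a,b}\rangle|^2.$$

\vskip 4pt\noindent
\underline{\bf Step 1: Truncation.} We restrict to the range
\begin{equation}\label{Range}
\left(1-\tfrac\eps2\right)\log T\le a_i\le(1+\eps')\log T\quad(1\le i<n),\qquad|b|\le T^{1+\eps'}.
\end{equation}
By \eqref{Crude}, $\sum_j|A_j(L)A_j(M)|\,e^{-2\lambda_j/T^2}\lambda_j^s\ll_sT^{C+2s}$. Also $(\det y)^Rd^*y=\prod y_i^{(R-i)(n-i)}dy_i/y_i$, which is integrable near $y_i=0$ for $R\ge n$. Hence \eqref{CrudeW} with large $s$ shows that the terms with some $a_i>(1+\eps')\log T$ contribute $\cO(T^{-\infty})$. By \eqref{CrudeW} with $s=0$, the remaining terms with some $a_i<(1-\frac\eps2)\log T$ contribute
$$\ll T^C\,\mathcal N^{1+\eps'}\,T^{-\frac\eps2(R-n)}.$$
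This is $\cO(\mathcal N/T)$ for $R\ge R_0(n)$. For the $a$ that are left, integration by parts in $\log y$ and \eqref{CrudeW} show that the terms with $|b|>T^{1+\eps'}$ contribute $\cO(T^{-\infty})$.

\vskip 4pt\noindent
\underline{\bf Step 2: Applying the trace formula.} The function
$$H(\alpha)=\frac T{\sqrt{8\pi}}\int_{-1}^1e^{-T^2t^2/8}\cos\big(t\sqrt{\lambda(\alpha)}\big)\,dt$$
is entire and symmetric, with $|H(\alpha)|\le e^{|\re\alpha|}$. When $\lambda(\alpha)\ge0$, it is real and equals $e^{-2\lambda(\alpha)/T^2}+\cO(e^{-T})$. Let $f=f_{a,b}$, with $a,b$ in the range \eqref{Range}. By Lemma \ref{Multiplier}, each of $f$ and $f_H$ forms an $\eps$-admissible pair with each of $L$ and $M$. By Cauchy's inequality and the diagonal case of \eqref{TraceFormula}, replacing $e^{-2\lambda_j/T^2}$ by $H(\alpha^{(j)})$ changes $\mathcal C_{a,b}$ by $\cO(e^{-T})$. So \eqref{TraceFormula} gives $\mathcal C_{a,b}=\delta_{L,M}\langle f_H,f\rangle+\cO(T^{-\eps/3})$. The sum of $D_a^R$ over the range \eqref{Range} is $\cO(\mathcal N^{1+\eps'})$. Therefore
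\begin{equation}\label{Asymptotic}
\mathcal C(L,M)=\delta_{L,M}\,\mathcal M+\cO\big(\mathcal N\,T^{-\eps/4}\big),\qquad\mathcal M:=\sum_{a,b}D_a^R\,\big\langle(f_{a,b})_H,f_{a,b}\big\rangle,
\end{equation}
where the sum is over the range \eqref{Range}. Note that $\mathcal M$ does not depend on $L$ or $M$.

\vskip 4pt\noindent
\underline{\bf Step 3: The main term.} By the Plancherel formula and Jensen's inequality,
$$\langle f_H,f\rangle\ge\|f\|^2\exp\left(-\frac{2\langle\Delta f,f\rangle}{T^2\|f\|^2}\right)-\cO(e^{-T}).$$
The first term on the right is always positive. It is $\gg1$ if all $a_i=\lfloor\log T\rfloor$ and $|b|\le T$. Hence $\mathcal M\gg\mathcal N$. Comparing \eqref{Asymptotic} with its special case $L=M=(1,\ldots,1)$ proves Theorem \ref{Main} with $\eta=\eps/4$. \qed

\section{\bf Bounding the geometric side}\label{SecGeom}

\subsection{\bf The terms other than $P^\flat_{M,f}$}
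The difference $P_{M,f}-P^\flat_{M,f}$ is the Poincar\'e sum of the restriction of $F_{M,f}$ to the complement of $\cG$. The following estimate is the heart of the paper. It is proved in Section \ref{SecMirabolic}.

\begin{thm}\label{Mass}
If $(M,f)$ is $\eps$-admissible, then
$$\boxed{\;\int\limits_{(\Gamma_n\bs\h^n)\smallsetminus\cG}|F_{M,f}|^2\;\ll\;T^{-\frac{\kappa(\kappa+1)}2-\frac32}.\;}$$
\end{thm}

Next we count the terms of $P_{M,f}$. Let $(M,f)$ satisfy (i) and (ii) of Definition \ref{Admissible}, and scale $\Z^ng$ to have covolume one. If the term attached to $\pm v$ is nonzero, then $|v|=(\det y)^{-1/n}$ for some $y$ with $My$ in the support of $f$. Thus
\begin{equation}\label{Length}
|v|=(\det M)^{\frac1n}\,T^{-\frac{n-1}2+\cO(\eps)}\qquad\text{and}\qquad|v|\le\rho:=T^{\kappa-\frac{n-1}2+n\eps}.
\end{equation}
Let $\nu(g)$ be the number of vectors of length at most $\rho$ in this lattice. Let $\Pi_0$ be the orthogonal projection onto the span of the $\phi_j$ with $\lambda_j\le T^{2+4\eps}$.

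\begin{prop}\label{Count}
If $\phi$ lies in the image of $\Pi_0$, then $\displaystyle\int_X\nu\,|\phi|^2\ll T^{\frac{\kappa(\kappa+1)}2+\frac12}\,\|\phi\|^2$.
\end{prop}

\begin{proof}
Let $\mu_1,\ldots,\mu_n$ be the successive minima of the scaled lattice, and put $B(g)=\max_d\mu_{d+1}/\mu_d$. By Minkowski's second theorem,
$$(\mu_1\cdots\mu_d)^n\asymp\prod_{i\le d<l}\frac{\mu_i}{\mu_l}\ge B(g)^{-nd(n-d)/2}.$$
So if $B(g)\le\beta T$ with $\beta\ge1$, then
\begin{equation}\label{NuBound}
\nu(g)\ll\max_{0\le d\le n}\frac{\rho^d}{\mu_1\cdots\mu_d}\ll(\beta T^\eps)^{n^2}\max_{0\le d\le n}T^{d\kappa-\frac{d(d-1)}2}=(\beta T^\eps)^{n^2}\,T^{\frac{\kappa(\kappa+1)}2}.
\end{equation}

Now suppose that $B(g)\ge\beta T$. By \eqref{Lift} there is a subspace $V$ with $\gap(V;g)\gg\beta T$, in the notation of Appendix \ref{App}. The constant term of $\phi$ along $\cU(V,V)$ vanishes. Take one $V$ in each dimension, and integrate the inequality of Lemma \ref{Poincare} over the region where $\gap(V;g)\gg\beta T$. These regions inject into the automorphic quotient, so \eqref{Nelson} gives, for every $s$,
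$$\int_{B(g)\ge\beta T}|\phi|^2\ll_s\big(T^{2\eps}/\beta\big)^{4s}\,\|\phi\|^2.$$
Use \eqref{NuBound} with $\beta=T^{3\eps}$ where $B(g)\le T^{1+3\eps}$, and combine the last two displays on dyadic ranges of $B(g)$ elsewhere. This gives the claim when $\eps$ is small.
\end{proof}

\begin{prop}\label{Upper}
If $(M,f)$ is $\eps$-admissible, then $\big\|\Pi P_{M,f}-\Pi_0P^\flat_{M,f}\big\|\ll T^{-1/2}$.
\end{prop}

\begin{proof}
Let $\phi$ be a unit vector in the image of $\Pi_0$. By unfolding, Cauchy's inequality and \eqref{Length},
$$\big|\big\langle P_{M,f}-P^\flat_{M,f},\phi\big\rangle\big|^2\le\int\limits_{(\Gamma_n\bs\h^n)\smallsetminus\cG}|F_{M,f}|^2\;\cdot\;\int_X\nu\,|\phi|^2\ll T^{-1}.$$
The last step uses Theorem \ref{Mass} and Proposition \ref{Count}.

It remains to bound $(\Pi-\Pi_0)P_{M,f}$. A lattice at which some term of $P_{M,\Delta^sf}$ is nonzero has, once scaled, a basis with all Gram--Schmidt lengths at least $T^{-C}$. So $\nu\ll T^C$ there. Cauchy's inequality and Lemma \ref{Parseval}(b) give $\|P_{M,\Delta^sf}\|\ll T^C\|\Delta^sf\|$. Since $\Delta^sP_{M,f}=P_{M,\Delta^sf}$, we get
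$$\|(\Pi-\Pi_0)P_{M,f}\|\le T^{-(2+4\eps)s}\,\|P_{M,\Delta^sf}\|\ll_sT^{C-2\eps s}.\qedhere$$
\end{proof}

\section{\bf Bounds for the mirabolic series $F_{M,f}$}\label{SecMirabolic}

In this section we prove Theorem \ref{Mass}. The twisting argument becomes weaker as the rank grows, so we first pass from rank $n$ to rank $k=4\kappa$.

\subsection{\bf Descent to rank $k$}
For $k\le i<n$ put
$$I_i=\int_{\Gamma_i\bs\h^n}\one\big[\mu_1(\Lambda_i(g))\le T^{1/2}\big]\;\big|F^{(i)}_{M,f}(g)\big|^2\,dg.$$
By Lemma \ref{Parseval}(a), the integral in Theorem \ref{Mass} equals $I_{n-1}$. The $i^{th}$ row of $g$ projects to a primitive vector of $\Lambda_i(g)$, and $\Lambda_{i-1}(g)$ is the quotient by this vector. Its length is $y_1\cdots y_{n-i}$, a $\Gamma_i$-invariant function. On the support of $F^{(i)}_{M,f}$, conditions (i) and (ii) give
\begin{equation}\label{Marked}
y_1\cdots y_{n-i}\ge T^{(n-i)(1-2\eps)}>T^{1/2}.
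\end{equation}
So a nonzero vector of $\Lambda_i(g)$ of length at most $T^{1/2}$ has nonzero image in $\Lambda_{i-1}(g)$. Lemma \ref{Parseval}(a) then shows that $I_i\le I_{i-1}$ for $k<i<n$. It is therefore enough to bound $I_k$.

\subsection{\bf Adelic formulation}
Write $\cP=\cP_k$ and $e=e_k$. For $g\in\cP(\R)$ put
$$F(g)=F^{(k)}_{M,f}\big(g\cdot(y_1,\ldots,y_{n-k},1,\ldots,1)\big).$$
The diagonal matrix here commutes with $\cP(\R)$. The variables $y_1,\ldots,y_{n-k}$ are passive. We suppress them, and all norms below include integration over them.

As $\cP(\Z)\bs\cP(\R)=\cP(\Q)\bs\cP(\A)/\cP(\widehat\Z)$, we may view $F$ as a function on $Y=\cP(\Q)\bs\cP(\A)$. The measure on $\Gamma_k\bs\h^n$ corresponds to a right Haar measure times a fixed power of $|\det g|_\A$. This measure is preserved by left and right translations whose determinant has absolute value one. Extend $\psi$ to $U_k(\Q)\bs U_k(\A)$ using the standard character $\prod\psi_v$ of $\A/\Q$. Then $F=\Theta(\Phi)$, where
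$$\Theta(\Phi)(g):=\sum_{\gamma\in U_k(\Q)\bs\cP(\Q)}\Phi(\gamma g),\qquad\Phi=\Phi_\infty\prod_p\Phi_p.$$
Each factor transforms on the left by $\psi_v$ under $U_k$, and has compact support modulo $U_k$. The factor $\Phi_\infty$ comes from $f$. The factor $\Phi_p$ is right $\cP(\Z_p)$-invariant, supported on $U_k(\Q_p)\,M'\,\cP(\Z_p)$, and equal to $1$ at the diagonal matrix $M'=(m_{n-k+1},\ldots,m_{n-1})$. For $p\nmid\det M$ its support is $U_k(\Q_p)\cP(\Z_p)$, and we then call it $\Phi_p^\circ$.

To $g\in\cP(\A)$ we attach the lattice $\Lambda_g$ of Appendix \ref{App}. It contains $e$ as a primitive vector of length one, and it is $\Lambda_k$ divided by $y_1\cdots y_{n-k}$. On the support of $F$ it has a basis whose Gram--Schmidt lengths start at $1$ and have successive ratios at least $T^{1-\eps}/m_i$, for $n-k<i<n$. Hence on this support
\begin{equation}\label{Support}
\covol(\Lambda_g)\ge T^{(1-\eps)\frac{k(k-1)}2-\kappa n-\eps},\qquad\mu_1(\Lambda_g)\ge T^{-\kappa n-1}.
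\end{equation}
Define
$$\mathfrak m(r):=\int_Y\one\big[\mu_1(\Lambda_g)\le r\big]\,|F(g)|^2.$$
Then $\mathfrak m(r)\le\|f\|^2\ll1$, and by \eqref{Marked},
\begin{equation}\label{IkBound}
I_k\le\mathfrak m(r_1),\qquad r_1:=T^{\frac12-n+k+2n\eps}.
\end{equation}

We need two more properties of $F$. First, for every left invariant differential operator $D$ on $\cP(\R)$ of order at most $2s$,
\begin{equation}\label{Sobolev}
\|DF\|\ll_DT^{2s(1+\eps)}.
\end{equation}
Indeed, the elements of degree at most $2s$ of the enveloping algebra of $\PGL(n,\R)$ form a finite dimensional space stable under $\mathrm O(n,\R)$. So $\|DF\|$ is bounded by a sum of norms $\|D'F^{(k)}_{M,f}\|$ in $L^2(\Gamma_k\bs\PGL(n,\R))$, with $D'$ in this space. These are $\ll\|(1+\Delta)^sf\|$ by \eqref{Nelson} and Lemma \ref{Parseval}(b). Second, $F$ is cuspidal in the following sense.

\begin{lem}\label{Cuspidal}
If $e\in V\ne\Q^k$, the constant term of $\Theta(\Phi)$ along $\cU=\cU(V,V)$ is zero.
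\end{lem}

\begin{proof}
Let $\gamma\in\cP(\Q)$. The group $\gamma^{-1}U_k\gamma$ is attached to a complete flag that begins with $\Q e$. Choose a basis $v_1=e,v_2,\ldots,v_k$ adapted to this flag such that $V$ is spanned by some of the $v_i$. There is an $i$ with $v_i\in V$ and $v_{i+1}\notin V$. The maps $v_{i+1}\mapsto v_{i+1}+xv_i$, fixing the other basis vectors, form a simple root subgroup of $\gamma^{-1}U_k\gamma$ that lies in $\cU$. Under it $\Phi(\gamma g)$ transforms by a nontrivial character. So each $\cU(\Q)$-orbit of terms in $\Theta(\Phi)$ has integral zero.
\end{proof}

\subsection{\bf A local computation}
Let $p$ be a prime and $K=\cP(\Z_p)$, and let $e_K$ be the idempotent that averages over $K$. For a compact open subgroup $J\subset\cP(\Q_p)$ with a character $\theta$, let $e_J$ be the idempotent that projects onto the vectors transforming by $\theta$ under $J$. Both act on functions by right translation. The function $\Phi_p'$ below is a special case of the Whittaker functions of Bushnell and Henniart \cite{BH98}.

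\begin{lem}\label{Local}
There exist $J$, $\theta$, a number $c>0$, and a function $\Phi_p'$ on $\cP(\Q_p)$, transforming by $\psi_p$ under $U_k(\Q_p)$ and compactly supported modulo this group, such that
\begin{enumerate}
\item[\rm(a)] the matrices in $J$ have entries in $p^{1-k}\Z_p$;
\item[\rm(b)] $e_Je_Ke_J=c^2e_J$;
\item[\rm(c)] $e_K\Phi_p'=c\,\Phi_p^\circ$ and $e_J\Phi_p^\circ=c\,\Phi_p'$;
\item[\rm(d)] $\Phi_p'$ is supported on matrices with determinant in $1+p\Z_p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I\subset\GL(k,\Z_p)$ be the group of matrices that are upper triangular unipotent modulo $p$. Put $J_0=I\cap\cP(\Q_p)$ and $\theta_0(x)=\psi_p\big(p^{-1}(x_{1,2}+\cdots+x_{k-1,k})\big)$. Then $\theta_0$ is the restriction of an affine generic character of $I$. That character extends to the group $\widetilde I$ generated by $I$, the center, and a matrix that normalizes $I$ and has $k^{th}$ power $p$. The extension induces compactly to an irreducible supercuspidal representation of $\GL(k,\Q_p)$ (a simple supercuspidal, see \cite{KL15}). By a theorem of Gelfand and Kazhdan, such a representation stays irreducible on $\cP(\Q_p)$ (see \cite[\S5]{BZ76}).

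All eigenvalues of an element of $\widetilde I$ have the same absolute value. So an element fixing $e$ lies in $\Z_p^\times I$, and hence $\widetilde I\cap\cP(\Q_p)=J_0$. The compact induction of $\theta_0$ from $J_0$ to $\cP(\Q_p)$ is thus a nonzero subrepresentation of an irreducible representation, and is irreducible. By Schur's lemma and Mackey's theorem, $e_{J_0}\,x\,e_{J_0}=0$ for all $x\in\cP(\Q_p)\smallsetminus J_0$.

Let $t=\diag(p^{k-1},\ldots,p,1)$, and put $J=t^{-1}J_0t$ and $\theta(x)=\theta_0(txt^{-1})=\psi_p(x_{1,2}+\cdots+x_{k-1,k})$. Then (a) holds. Since $\theta$ is trivial on $J\cap K$, (b) holds with $c=[K:J\cap K]^{-1/2}$.

The characters $\theta$ and $\psi_p$ agree on $J\cap U_k(\Q_p)$. Let $\Phi_p'$ be a positive multiple of the function $ux\mapsto\psi_p(u)\theta(x)$ supported on $U_k(\Q_p)J$. It satisfies (d). The group $J$ is the product of $J\cap U_k(\Q_p)$ and its lower triangular subgroup, and the latter lies in $K$. So $\Phi_p'$ is supported in $U_k(\Q_p)K$ and is nonnegative on $K$. Hence $e_K\Phi_p'$ is a positive multiple of $\Phi_p^\circ$, and we scale $\Phi_p'$ to make this multiple $c$. Then $e_J\Phi_p^\circ=c^{-1}e_Je_Ke_J\Phi_p'=c\,\Phi_p'$.
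\end{proof}

By (b), the operators $e_Ke_J$ and $e_Je_K$ have norm at most $c$ whenever $J$ and $K$ act unitarily.

\subsection{\bf The twisting argument}
The idea is as follows. Replacing $\Phi_p^\circ$ by $\Phi_p'$ gives a function that lives on a single residue class of the determinant modulo $p$. This is where we use that there is only one index $M$. Deep in the cusp, on the other hand, $F$ is almost invariant under a group that permutes these classes. So only a small part of the mass can lie there.

\begin{lem}\label{Twist}
Let $r_0=T^{3-k-\frac n2-5k\eps}$. For $r\le r_0$ we have
$$\mathfrak m(r)\ll T^{-\eps}\;\mathfrak m\big((2T^\eps)^{k-1}r\big)+\cO(T^{-\infty}).$$
\end{lem}

\begin{proof}
Put $B=T^{1+2\eps}$. Let $g$ be in the support of $F$, with $\mu_1(\Lambda_g)\le r$. Since $2\kappa n/k=n/2$, \eqref{Support} gives $\covol(\Lambda_g)^{2/k}/r\ge T^\eps B^{2(k-2)}$. So Lemma \ref{Shape} provides a subspace $V$ with $\gap(V;g)\ge B$. The $\cP(\Q)$-orbit of $V$ is determined by its dimension and by whether it contains $e$. It therefore suffices to treat each of finitely many fixed subspaces $V$. Let $\cQ$ be the stabilizer of $V$ in $\cP$. Recall from Appendix \ref{App} that the part of $\cQ(\Q)\bs\cP(\A)$ where $\gap(V;g)>1$ injects into $Y$.

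Suppose that $e\in V$. Then Lemmas \ref{Cuspidal} and \ref{Poincare}, together with \eqref{Sobolev}, show that the region $\gap(V;g)\ge B$ contributes $\cO(T^{-\infty})$.

Suppose that $e\notin V$. We may take $V=\langle e_1,\ldots,e_d\rangle$ with $1\le d\le k-2$. Put $V'=V+\Q e$ and $\cU=\cU(V,V')$, so that $\cQ/\cU=\GL(d)\times\cP_{k-d}$. In this case Lemma \ref{Shape} also gives $\gap(V,V';g)\ge B$. Let $\mathfrak c(g)$ be the largest integer dividing the image of $e$ in $\Lambda_g/V$. By \eqref{Support},
$$\mathfrak c(g)\le\mu_1(\Lambda_g/V)^{-1}\le\mu_1(\Lambda_g)^{-1}\le T^{\kappa n+1}.$$
Fix $\lfloor(\kappa n+1)/\eps\rfloor+1$ primes in $[T^\eps,2T^\eps]$ that do not divide $\det M$. At least one of them does not divide $\mathfrak c(g)$. So it suffices to bound $\|\one_ZF\|^2$ for each of these primes $p$, where
$$Z=\Big\{g\in\cQ(\Q)\bs\cP(\A)\;:\;\mu_1(\Lambda_g)\le r,\ \ \gap(V;g)\ge B,\ \ \gap(V,V';g)\ge B,\ \ p\nmid\mathfrak c(g)\Big\}.$$

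\vskip 4pt\noindent
\underline{\bf Step 1: Extra invariance on $Z$.} For $a\in\Z_p^\times$ let $z(a)=\diag(aI_d,I_{k-d})\in\cQ(\Q_p)$. It is central modulo $\cU$, so $\cQ(\Q)$ normalizes the group $S=\cU(\A)\,z(\Z_p^\times)$. For a function $G$ on $\cQ(\Q)\bs\cP(\A)$, let $G_S(g)$ be the average of $G(sg)$ over the compact space $\cU(\Q)\bs S$. This operation commutes with right translations.

Left multiplication by $S$ does not change $\Lambda_g\cap V$ or $\Lambda_g/V$. Moreover $\mu_1(\Lambda_g)=\mu_1(\Lambda_g\cap V)$ when $\gap(V;g)>1$. So $Z$ is left $S$-invariant. It is also right $K$-invariant.

Let $g\in Z$. Since $p\nmid\mathfrak c(g)$, the module $\Z_p^k$ has a basis whose first $d$ vectors span $(V\otimes\Q_p)g_p$ and whose last vector is $e$. In other words $g_p=b\sigma$ with $b\in\cQ(\Q_p)$ and $\sigma\in K$. Hence $z(a)g_p\in\cU(\Q_p)\,g_p\,K$, so $F_S$ agrees on $Z$ with the constant term $F_\cU$. By Lemma \ref{Poincare} and \eqref{Sobolev},
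\begin{equation}\label{Step1}
\|\one_ZF\|\le\|\one_ZF_S\|+\cO(T^{-\infty}).
\end{equation}

\vskip 4pt\noindent
\underline{\bf Step 2: Changing the vector at $p$.} Let $F'$ be obtained from $F=\Theta(\Phi)$ by replacing $\Phi_p^\circ$ with $\Phi_p'$. By Lemma \ref{Local}(c), $e_KF'=cF$ and $e_JF=cF'$. The set $ZJ$ is left $S$-invariant and right $J$-invariant, so $G=\one_{ZJ}F'_S$ satisfies $e_JG=G$. On the $K$-invariant set $Z$ we have $e_KG=cF_S$. Hence $c\,\|\one_ZF_S\|\le\|e_Ke_JG\|\le c\,\|G\|$, that is,
\begin{equation}\label{Step2}
\|\one_ZF_S\|\le\|\one_{ZJ}F'_S\|.
\end{equation}

\vskip 4pt\noindent
\underline{\bf Step 3: The saving.} Consider the class of $\det g$ in
$$\A^\times\Big/\Big(\Q^\times\cdot\R^\times\cdot(1+p\Z_p)\prod_{p'\ne p}\Z_{p'}^\times\Big)\;\cong\;(\Z/p\Z)^\times/\{\pm1\}.$$
By Lemma \ref{Local}(d) and the description of the factors $\Phi_{p'}$, this class is constant on the support of $F'$. Left multiplication by $uz(a)\in S$ multiplies the class by $a^d$. So for each $g$, the set of $s\in\cU(\Q)\bs S$ with $F'(sg)\ne0$ has measure at most $2d/(p-1)$. By Cauchy's inequality, $|F'_S|^2\le\frac{2d}{p-1}\big(|F'|^2\big)_S$. Integrating over the $S$-invariant set $ZJ$ gives
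\begin{equation}\label{Step3}
\|\one_{ZJ}F'_S\|^2\le\frac{2k}{p-1}\,\|\one_{ZJ}F'\|^2.
\end{equation}

\vskip 4pt\noindent
\underline{\bf Step 4: Changing back.} By Lemma \ref{Local}(a), $p^{k-1}\Lambda_g\subset\Lambda_{gx}\subset p^{1-k}\Lambda_g$ for $x\in J$. So on $ZJ$ we have $\gap(V;g)\ge p^{2-2k}B>1$ and $\mu_1(\Lambda_g)\le p^{k-1}r$. Thus $ZJ$ injects into $Y$, and its image lies in the $K$-invariant set $Z'=\{g\in Y:\mu_1(\Lambda_g)\le p^{k-1}r\}$. The image is $J$-invariant, so on it we have $cF'=e_JF=e_Je_K(\one_{Z'}F)$. Hence
\begin{equation}\label{Step4}
\|\one_{ZJ}F'\|^2\le\|\one_{Z'}F\|^2=\mathfrak m\big(p^{k-1}r\big).
\end{equation}
The lemma follows from \eqref{Step1}--\eqref{Step4}.
\end{proof}

\subsection{\bf Proof of Theorem \ref{Mass}}
We have $r_1/r_0=T^{-(\frac n2-2k+\frac52)+\cO(\eps)}<1$. Let $l$ be the largest integer with $(2T^\eps)^{(k-1)l}r_1\le r_0$. Then $l=\cO(1/\eps)$ is bounded, so we may apply Lemma \ref{Twist} $l$ times. With \eqref{IkBound} this gives
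$$I_k\le\mathfrak m(r_1)\ll T^{-\eps l}\ll T^\eps\Big(\frac{r_1}{r_0}\Big)^{\frac1{k-1}}=T^{-\frac{n-16\kappa+5}{2(4\kappa-1)}+\cO(\eps)}.$$
Since $n\ge4(\kappa+1)^3$,
$$\frac{n-16\kappa+5}{2(4\kappa-1)}-\left(\frac{\kappa(\kappa+1)}2+2\right)\ge\frac{9\kappa^2-19\kappa+13}{2(4\kappa-1)}>0.$$
This proves Theorem \ref{Mass} when $\eps$ is small. \qed

\section{\bf Removing the continuous spectrum}\label{SecEis}

It remains to show that $P^\flat_{M,f}$ is close to $\Pi_0P^\flat_{M,f}$. Following Lindenstrauss and Venkatesh \cite{LV07}, we use the relation that ties the Satake parameters of an Eisenstein series to its Langlands parameter.

\subsection{\bf A polynomial that vanishes on Eisenstein series}
Let $\mathcal R$ be the ring of symmetric regular functions on the torus $\{x\in\C^n:x_1\cdots x_n=1\}$. The characters $\chi_q$ form a basis of $\mathcal R$, and they are orthonormal as functions on $\SU(n)$. For $I\subset\{1,\ldots,n\}$ write $x_I=\prod_{i\in I}x_i$. Put
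$$\aleph(x,z)=\prod_{I,I'}\big(z_{I'}-x_I\big)\in\mathcal R\otimes\mathcal R,$$
where $I$ and $I'$ run over all nonempty proper subsets.

Let $E$ be an unramified spherical Eisenstein series induced from cusp forms on a proper Levi subgroup, with Langlands parameter $\alpha$ and Satake parameters $z(p)$. The central character of the first block of the Levi subgroup is a power of the idele norm. So there are nonempty proper $I,I'$ such that $z(p)_{I'}$ equals $(p^\alpha)_I$ or its inverse. That inverse is obtained by replacing $I$ with its complement. In either case
\begin{equation}\label{Vanish}
\aleph\big(p^\alpha,z(p)\big)=0\qquad\text{for all primes }p.
\end{equation}

\begin{lem}\label{Null}
There exist $b_q\in\mathcal R$, indexed by a finite set of nonzero $q\in\Z_{\ge0}^{n-1}$ and depending only on $n$, such that $\aleph(x,z)$ divides $1+\sum_qb_q(x)\chi_q(z)$.
\end{lem}

\begin{proof}
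Expand each multiple of $\aleph$ in the basis $\chi_q(z)$. The resulting coefficients of $\chi_0=1$ form an ideal of $\mathcal R$. Fix a point $x$ of the torus. The function $\aleph(x,\cdot)$ is not identically zero, and its complex conjugate on $\SU(n)$ is an element $\xi\in\mathcal R$. The coefficient of $\chi_0$ in $\aleph\cdot(1\otimes\xi)$ takes the value $\int_{\SU(n)}|\aleph(x,z)|^2dz>0$ at $x$. So the ideal has no zeros, and by the Nullstellensatz it contains $1$.
\end{proof}

\subsection{\bf A cuspidal combination of Poincar\'e series}
Let $(M,f)$ be $\eps$-admissible. Let $\mathcal S$ be the set of primes in $[T^\eps,2T^\eps]$ that do not divide $\det M$. Then $\#\mathcal S\gg T^\eps/\log T$. For $p\in\mathcal S$, let $f_{p,q}$ be the function given by Lemma \ref{Multiplier} with $H(\alpha)=b_q(p^\alpha)$. In that lemma we may take $C_0\ll1$ and $b\ll\log p$. Hence the pairs $(Mp^q,f_{p,q})$ are $C\eps$-admissible, and $\|f_{p,q}\|\ll1$. Define
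$$\widetilde P=P_{M,f}+\frac1{\#\mathcal S}\sum_{p\in\mathcal S}\sum_qP_{Mp^q,f_{p,q}}.$$
Define $\widetilde F$ and $\widetilde P^\flat$ by the same linear combination of the functions $F$ and $P^\flat$.

\begin{prop}\label{Combination}
The function $\widetilde P$ is cuspidal. Moreover $\|\widetilde P^\flat-P^\flat_{M,f}\|\ll T^{-\eps/3}$ and $\|\widetilde P\|\ge\|\widetilde P^\flat\|$.
\end{prop}

\begin{proof}
In Langlands' decomposition \cite{MW95}, the complement of the cusp forms is built from residual forms and Eisenstein series. Among these, only the Eisenstein series induced from cusp forms have nondegenerate Fourier coefficients. The others are orthogonal to all our Poincar\'e series, by unfolding (compare \cite[\S3]{GSW21}). For an Eisenstein series $E$ induced from cusp forms, \eqref{Coefficient}, \eqref{Shintani} and \eqref{Unfold} hold up to a factor independent of $M$. Since $p\nmid\det M$, we get
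$$\langle E,\widetilde P\rangle=\langle E,P_{M,f}\rangle\cdot\frac1{\#\mathcal S}\sum_{p\in\mathcal S}\Big(1+\sum_qb_q(p^\alpha)\chi_q\big(z(p)\big)\Big).$$
This is zero by Lemma \ref{Null} and \eqref{Vanish}. So $\widetilde P$ is cuspidal.

The indices $Mp^q$ are distinct. By Lemma \ref{Parseval}(b),
$$\|\widetilde P^\flat-P^\flat_{M,f}\|^2\le\|\widetilde F-F_{M,f}\|^2\ll(\#\mathcal S)^{-1}\ll T^{-2\eps/3}.$$

Finally, \eqref{Length} shows that the lengths of any two vectors contributing to $\widetilde P$ at a given lattice differ by a factor $T^{\cO(\eps)}<T^{1/2}$. So if $g\in\cG$ and $\widetilde F(g)\ne0$, only the last row of $g$ contributes, and $\widetilde P(g)=\widetilde F(g)$. Thus $|\widetilde P|\ge|\widetilde P^\flat|$ everywhere.
\end{proof}

\subsection{\bf Proof of Theorem \ref{Trace}}
We use Section \ref{SecGeom} with $C\eps$ in place of $\eps$, also in the definition of $\Pi_0$. By Propositions \ref{Combination} and \ref{Upper},
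$$\|\widetilde P^\flat\|\le\|\widetilde P\|=\|\Pi\widetilde P\|\le\|\Pi_0\widetilde P^\flat\|+\cO(T^{-1/2}).$$
Since $\|\widetilde P^\flat\|\ll1$, it follows that
$$\|\widetilde P^\flat-\Pi_0\widetilde P^\flat\|^2=\|\widetilde P^\flat\|^2-\|\Pi_0\widetilde P^\flat\|^2\ll T^{-1/2}.$$
By Proposition \ref{Combination} again, $\|P^\flat_{M,f}-\Pi_0P^\flat_{M,f}\|\ll T^{-\eps/3}$. Together with Proposition \ref{Upper}, this proves \eqref{FirstTerm}.

By \eqref{Unfold}, the left side of \eqref{TraceFormula} is $\langle\Pi P_{M,f'},\Pi P_{L,f}\rangle$. By \eqref{FirstTerm} and Theorem \ref{Mass}, this equals
$$\int_\cG F_{M,f'}\overline{F_{L,f}}+\cO\big(T^{-\eps/3}\big)=\langle F_{M,f'},F_{L,f}\rangle+\cO\big(T^{-\eps/3}\big).$$
Lemma \ref{Parseval}(b) now gives \eqref{TraceFormula}. \qed

\appendix
\section{\bf Lattice bounds}\label{App}

For $g=(g_\infty,g_f)\in\GL(m,\A)$, let $\Lambda_g=\{v\in\Q^m:vg_f\in\widehat\Z^m\}$, with the Euclidean norm $v\mapsto|vg_\infty|$. For a subspace $V\subset\Q^m$, the lattice $\Lambda/V$ is the projection of $\Lambda$ orthogonal to $V$. Suppose that $V$ is spanned by $d=\dim V$ lattice vectors of length at most $\rho$. Then every vector of $\Lambda/V$ has a lift that is longer by at most $d\rho$. Hence
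\begin{equation}\label{Lift}
\mu_1(\Lambda/V)\ge\mu_{d+1}(\Lambda)-d\rho.
\end{equation}

For $0\ne V\subset V'\ne\Q^m$ and $d=\dim V$, put
$$\gap(V,V';g)=\frac{\mu_1(\Lambda_g/V')}{\mu_d(\Lambda_g\cap V)},\qquad\gap(V;g)=\gap(V,V;g).$$
Let $\cU(V,V')$ be the group of matrices $1+\xi$ with $V'\xi=0$ and $\Q^m\xi\subset V$. Both gaps are invariant under left multiplication by its adelic points.

Let $\mathbf H$ be $\GL(m)$ or $\cP_m$, and let $\cQ$ be the stabilizer of $V$ in $\mathbf H$. If $\gap(V;g)>1$, then $V$ is the span of the vectors of length at most $\mu_d(\Lambda_g)$, so it is determined by $d$ and $g$. Therefore the subset of $\cQ(\Q)\bs\mathbf H(\A)$ on which $\gap(V;g)>1$ injects into $\mathbf H(\Q)\bs\mathbf H(\A)$.

\begin{lem}\label{Poincare}
Suppose that $\cU=\cU(V,V')$ lies in $\mathbf H$. Let $F$ be a smooth function on $\mathbf H(\Q)\bs\mathbf H(\A)/\mathbf H(\widehat\Z)$, and let $F_\cU$ be its constant term along $\cU$. If $\gap(V,V';g)\ge B$, then for every integer $s\ge0$
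$$\int\limits_{\cU(\Q)\bs\cU(\A)}|F(ug)-F_\cU(g)|^2\,du\;\ll_s\;B^{-4s}\sum_D\int\limits_{\cU(\Q)\bs\cU(\A)}|DF(ug)|^2\,du.$$
Here $D$ runs over a basis of the left invariant differential operators on $\mathbf H(\R)$ of order at most $2s$.
\end{lem}

\begin{proof}
By strong approximation, $u\mapsto F(ug)$ is a function on the torus $\cU(\R)/\Hom(\Lambda_g/V',\Lambda_g\cap V)$. Give its tangent space the norm $\xi\mapsto|g_\infty^{-1}\xi g_\infty|$. Unit tangent vectors then act through unit vectors of the Lie algebra of $\mathbf H(\R)$.

By Mahler's transference theorem, the dual of $\Lambda_g/V'$ is spanned over $\Q$ by vectors of length $\ll\mu_1(\Lambda_g/V')^{-1}$. So the period lattice of the torus is spanned over $\Q$ by maps of rank one and norm $\ll1/B$. A nonzero frequency takes a nonzero integer value on one of them, so it has norm $\gg B$. Parseval's identity on the torus gives the result.
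\end{proof}

\begin{lem}\label{Shape}
Let $k\ge3$, $B\ge1$, $r<1$ and $g\in\cP_k(\A)$. Suppose that $\mu_1(\Lambda_g)\le r$, and that $\covol(\Lambda_g)^{2/k}/r$ exceeds $B^{2(k-2)}$ by a sufficiently large factor depending on $k$. Then there is a subspace $0\ne V\ne\Q^k$ with $\gap(V;g)\ge B$ such that one of the following holds:
\begin{enumerate}
\item[\rm(a)] $e_k\in V$;
\item[\rm(b)] $e_k\notin V$, $\dim V\le k-2$, and $\gap(V,V+\Q e_k;g)\ge B$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu_i$ and $\mu_i'$ be the successive minima of $\Lambda=\Lambda_g$ and $\Lambda'=\Lambda/\Q e_k$. Since $e_k$ is primitive of length one, the two lattices have the same covolume. Since $r<1$, we have $\mu_1'\le\mu_1\le r$. By Minkowski's second theorem,
$$\prod_{d=1}^{k-2}\frac{\mu'_{d+1}}{\mu_d}\asymp\frac{\mu_{k-1}\mu_k}{\mu_1'}\gg\frac{\covol(\Lambda)^{2/k}}r.$$
So there is $d\le k-2$ with $\mu'_{d+1}\ge B_1^2\,\mu_d$, where $B_1=(k+1)B$.

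Choose independent vectors realizing the minima $\mu_i$, and let $V_i$ be the span of the first $i$ of them. We always have $\mu'_{d+1}\le\mu_{d+2}$, and we have $\mu'_{d+1}\le\mu_{d+1}$ if $e_k\notin V_{d+1}$.

If $\mu_{d+1}<B_1\mu_d$, it follows that $e_k\in V_{d+1}$ and $\mu_{d+2}\ge B_1\mu_{d+1}$. By \eqref{Lift}, $V=V_{d+1}$ has $\gap(V;g)\ge B$, and (a) holds.

If $\mu_{d+1}\ge B_1\mu_d$, take $V=V_d$. Again $\gap(V;g)\ge B$ by \eqref{Lift}. If $e_k\notin V$, the image of $V$ in $\Lambda'\otimes\Q$ has dimension $d$ and is spanned by vectors of length at most $\mu_d$. Applying \eqref{Lift} to $\Lambda'$ gives $\mu_1\big(\Lambda/(V+\Q e_k)\big)\ge\mu'_{d+1}-d\mu_d\ge B\mu_d$, which is (b).
\end{proof}

\end{document}
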